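# Global well-posedness of the cubic NLS on the line in the optimal range of modulation spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all modulation spaces $M^s_{p,q}(\mathbb R)$, $q<\infty$, in which the cubic nonlinear Schrödinger equation has a smooth local flow. In all of them the flow is global, for both signs of the nonlinearity. The range includes $M_{\infty,2}$, whose elements need be neither bounded nor decaying. We also prove unconditional uniqueness with no restriction on $p$.

## 1. Introduction

We study
$$iu_t+u_{xx}=2\sigma|u|^2u,\qquad u(0)=f,\qquad x\in\mathbb R, \tag{1}$$
where $\sigma=1$ (defocusing) or $\sigma=-1$ (focusing). Fix $\varphi\in C_c^\infty((-1,1))$ with $\sum_{n\in\mathbb Z}\varphi(\cdot-n)=1$. Put $f_n=\Box_nf=\varphi(-i\partial_x-n)f$ and
$$\|\alpha\|_{\ell^q_s}=\|\langle n\rangle^s\alpha_n\|_{\ell^q},\qquad \|f\|_{M^s_{p,q}}=\big\|(\|f_n\|_p)_n\big\|_{\ell^q_s},\qquad M_{p,q}=M^0_{p,q}.$$
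We always take $q<\infty$, so that $S(t)=e^{it\partial_x^2}$ is strongly continuous.

### Known results

Chaichenets, Hundertmark, Kunstmann and Pattakos [3] constructed local weak solutions in the extended sense for $s\ge0$, $1\le q\le2$ and $2\le p<10q'/(q'+6)$. They proved unconditional uniqueness if, in addition, $p\le3$ and either $q\le\frac32$ or $s>\frac23-\frac1q$. For $H^{1/6}$ see [9, 15].

*Local theory.* Local well-posedness is also known:

- when the space is an algebra, that is, for $q=1$, $s\ge0$ or for $s>1-1/q$ [1];
- in $M_{2,q}$ (Guo [8]);
- in $M_{4,2}$ and in $M^s_{6,2}$, $s>0$ (Schippa [17]);
- in $M_{p,q}$ for $1/q>|1-2/p|$, with equality allowed for $p\ge4$ (Klaus [12]).

Klaus also showed that analytic well-posedness fails for $s<0$.

*Global theory.* Global well-posedness is known for $p=2$ (Oh and Wang [16], see also [12]) and for some $p<2$ [12]. Global solutions exist for data in $M_{p,p'}$ with $p$ near $2$ [4]. For general finite $p$ there are defocusing results at high regularity, for example in $M^1_{p,1}$ [6, 12, 17]. For non-decaying data, the best results I know are two from 2026:

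- Kotani, Wang, Xu and Zhang [14] proved global well-posedness in $M^5_{\infty,1}$ for both signs.
- Klaus [13] proved it in $M_{\infty,1}$ for the defocusing sign.

### The result

Call $(p,q,s)$ **admissible** if
$$s\ge0\ \text{ and }\ s+\frac1p+\frac1q>\frac12,\qquad\text{or}\qquad (p,q,s)=(\infty,2,0).$$

**Theorem 1.** *Let $\sigma=\pm1$, $1\le p\le\infty$, $1\le q<\infty$, $s\in\mathbb R$ and $Y=M^s_{p,q}(\mathbb R)$.*

**(A)** *If $(p,q,s)$ is admissible, then (1) is globally well posed in $Y$. Every $f\in Y$ has a solution $u\in C(\mathbb R;Y)$, unique in the class described in Section 2. For every $T$, the solution map $Y\to C([-T,T];Y)$ is real analytic. The solution is the limit of the classical solutions with data $f^N=\sum_{|n|\le N}f_n$. For $p<\infty$ it is a weak solution in the extended sense of [3].*

**(B)** *If $(p,q,s)$ is not admissible, then for no $T>0$ does the solution map on Schwartz data extend to a $C^3$ map from a neighbourhood of $0$ in $Y$ to $C([0,T];Y)$.*

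**(C)** *Suppose that*
$$q\le\tfrac32,\ s\ge0;\qquad\text{or}\qquad \tfrac32<q\le3,\ s\ge\tfrac23-\tfrac1q;\qquad\text{or}\qquad q>3,\ s>\tfrac23-\tfrac1q .$$
*Then, for every $p$, we have $Y\subset L^3_{\rm loc}$, and the solution in (A) is the only distributional solution in $C([0,T];Y)$ with datum $f$.*

Compared with [3], the restrictions on $p$ disappear, the range of $q$ becomes optimal, and the solutions are global. Both the local and the global range strictly contain the ranges listed above.

In particular, (A) covers the focusing equation in $M_{\infty,1}$, which was left open in [13]. The space $M_{\infty,2}$ is much larger. It contains every finite sum of $L^2(\mathbb R)$ functions, periodic $L^2_{\rm loc}$ functions with arbitrary periods, and bounded uniformly Hölder functions of exponent $>\frac12$.

Optimality in (B) refers to smooth dependence on the data. A merely continuous flow can exist outside the admissible range, as it does in $H^s$ for $-\frac12<s<0$ [10].

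### Methods and credit

Section 3 combines one differentiation by parts, as in [3], with Hölder norms in time, in the spirit of nonlinear Young integration [5]. Section 4 uses a vector-valued variant of Grünrock's Fourier–Lebesgue restriction norms [7].

The global argument uses the Zakharov–Shabat system [18]. Boosted and rescaled conserved quantities come from [11, 16], and microscopic conservation laws from [10]. Positive Riccati densities on long spatial windows come from [13]. The main new step is Lemma 9, which excludes concentration, for both signs, by subharmonicity in the spectral parameter.

We use standard interpolation theorems [2] and Sobolev product estimates, but no earlier well-posedness theorem.

## 2. Preliminaries

The *spectrum* of a function is the support of its spatial Fourier transform. On functions with spectrum in an interval of bounded length, Bernstein's inequalities hold and $S(t)$, $|t|\le2$, is bounded on every $L^p$, uniformly in the interval. For $s\ge0$ we have $\ell^q_s\subset\ell^r$ if $r\ge q$ or $1/r<s+1/q$. The subscript "ul" denotes a uniformly local norm at unit scale. By the symmetry $u\mapsto\bar u(-t)$, it suffices to consider $t\ge0$.

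An admissible triple is of **type I** if $q\le2$ or $s+1/q>1/2$. Then either $(q,s)=(2,0)$, or $\ell^q_s\subset\ell^r$ for some $1<r<2$. The other admissible triples are of **type II**. They satisfy $q>2$, $0\le s\le\frac12-\frac1q$ and $p<\infty$.

### The trilinear operator

With $v=S(-t)u$, equation (1) becomes
$$v=f-2i\sigma\,\mathcal I(v,v,v),\qquad \mathcal I(v^1,v^2,v^3)(t)=\int_0^t\mathcal T_{t'}\big(v^1(t'),v^2(t'),v^3(t')\big)\,dt', \tag{2}$$
where
$$\mathcal T_t(f^1,f^2,f^3)=S(-t)\big[S(t)f^1\,\overline{S(t)f^2}\,S(t)f^3\big].$$
This operator has symbol $e^{it\Phi}$, where $\Phi=2(\xi_2-\xi_1)(\xi_2-\xi_3)$. We parametrize integer frequencies by
$$n_1=n+h,\qquad n_2=n+h+l,\qquad n_3=n+l .$$
The symmetry between the first and third factors allows us to assume $|h|\le|l|$ in estimates.

Suppose $f^j$ has spectrum in $[n_j-1,n_j+1]$. Then $\mathcal T_t(f^1,f^2,f^3)$ has spectrum in $[n-3,n+3]$. For $|t|\le 2$ and any $a\in\{1,2,3\}$,
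$$\|\mathcal T_t(f^1,f^2,f^3)\|_p\lesssim\|f^a\|_p\prod_{j\ne a}\|f^j\|_\infty . \tag{3}$$

If $|h|,|l|\ge5$, there is an operator $\widetilde{\mathcal T}_t$ on such triples with
$$\partial_t\widetilde{\mathcal T}_t=\mathcal T_t,\qquad \|\widetilde{\mathcal T}_t(f^1,f^2,f^3)\|_p\lesssim\frac1{|hl|}\|f^a\|_p\prod_{j\ne a}\|f^j\|_\infty . \tag{4}$$
Indeed, fix $\chi\in C_c^\infty((-2,2))$ equal to $1$ near $[-1,1]$. The symbol $(i\Phi)^{-1}\prod_j\chi(\xi_j-n_j)$ is supported in a cube of side $4$, and each of its derivatives is $O(|hl|^{-1})$. Its kernel therefore has $L^1(\mathbb R^3)$ norm $O(|hl|^{-1})$. Use this multiplier in place of the pointwise product in $\mathcal T_t$.

### The iteration scheme

Call $v$ *elementary* if $v\in C^\infty([0,T];L^p)$ and its spectrum lies in a fixed compact set. For $0<T\le1$ we shall define Banach spaces $X_T(Y)\subset C([0,T];Y)$ in which elementary functions are dense. This inclusion, and the inclusion of $Y$ as constant functions, are bounded uniformly in $T$. Restriction to a subinterval does not increase the norm.

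Say that $Z$ *controls* $Y$ if $Y\subset Z$, $X_T(Y)\subset X_T(Z)$ uniformly in $T$, and, for some $\theta>0$,
$$\|\mathcal I(v^1,v^2,v^3)\|_{X_T(Y)}\lesssim T^\theta\sum_{a=1}^3\|v^a\|_{X_T(Y)}\prod_{j\ne a}\|v^j\|_{X_T(Z)} \tag{5}$$
for elementary $v^j$.

In this case $Y$ controls itself, and $\mathcal I$ extends continuously to $X_T(Y)$. Picard iteration solves (2) for a time depending only on $\|f\|_Y$. The solution is unique in $X_T(Y)$, and it depends on $f$ analytically, with Lipschitz bounds on balls. On longer intervals, a *solution* is a function that solves (2) in this sense after each time translation.

Suppose $Z$ also controls itself. By induction, the term of degree $2k+1$ in the Picard series has $X_T(Y)$ norm at most $C(CT^\theta\|f\|_Z^2)^k\|f\|_Y$. Hence the lifespans in $Y$ and in $Z$ are equal.

Let $P_N$ be Fourier multipliers with compactly supported symbols, uniformly bounded on $L^p$, and converging strongly to the identity on band-limited $L^p$ functions. For both norms below, they are uniformly bounded on $X_T(Y)$, so $P_Nv\to v$ by density. Therefore
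$$|P_Nu|^2P_Nu=(\partial_t-i\partial_x^2)\,S(t)\,\mathcal I(P_Nv,P_Nv,P_Nv)$$
converges in distributions to a limit independent of $(P_N)$, and (1) holds with this limit as the nonlinearity. For $p<\infty$ this gives a weak solution in the extended sense of [3].

## 3. Local theory for type I

For $g:[0,T]\to L^p$ put
$$\|g\|_{p,T}=\sup_t\|g(t)\|_p+T^{1/2}\sup_{t\ne t'}\frac{\|g(t)-g(t')\|_p}{|t-t'|^{1/2}} .$$
Let $X_T(M^s_{p,q})$ be the closure of the elementary functions in the norm $\|(\|v_n\|_{p,T})_n\|_{\ell^q_s}$. Set $k(h,l)=|hl|^{-1/2}$ if $|h|,|l|\ge5$, and $k(h,l)=1$ otherwise.

**Lemma 2.** *If $g^j(t)$ has spectrum in $[n_j-1,n_j+1]$, then for each $a$,*
$$\|\mathcal I(g^1,g^2,g^3)\|_{p,T}\lesssim T^{1/2}k(h,l)\,\|g^a\|_{p,T}\prod_{j\ne a}\|g^j\|_{\infty,T}.$$

*Proof.* Normalize the three norms to $1$. It suffices to bound the $L^p$ norm of the integral over an interval $J\subset[0,T]$ by $C|J|^{1/2}k(h,l)$. Put $\mu=|hl|$. If $\min(|h|,|l|)\le4$ or $|J|\le1/\mu$, this follows from (3).

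Otherwise, replace each $g^j$ by its piecewise linear interpolant on a partition of $J$ with steps between $1/\mu$ and $2/\mu$. The interpolation errors are $O((T\mu)^{-1/2})$, and the derivatives of the interpolants are $O((\mu/T)^{1/2})$. Estimate the errors by (3), and integrate the main term by parts using (4). The total is at most a constant times
$$|J|(T\mu)^{-1/2}+\mu^{-1}\big(1+|J|(\mu/T)^{1/2}\big)\lesssim(|J|/\mu)^{1/2}.\qquad\square$$

For nonnegative sequences $\alpha^j,\beta^j$ define
$$Q_n=\sum_{h,l}k(h,l)\min_a\Big(\alpha^a_{n_a}\prod_{j\ne a}\beta^j_{n_j}\Big).$$

**Lemma 3.**

(i) *If $1<r\le2$, then $\|Q\|_{\ell^r}\lesssim\sum_a\|\alpha^a\|_{\ell^r}\prod_{j\ne a}\|\beta^j\|_{\ell^2}$.*

(ii) *If $1<r<2$ and $s\ge0$, then $\|Q\|_{\ell^q_s}\lesssim\sum_a\|\alpha^a\|_{\ell^q_s}\prod_{j\ne a}\|\beta^j\|_{\ell^r}$.*

*Proof.* Assume $|h|\le|l|$.

(i) Let $\mathcal M$ be the discrete Hardy–Littlewood maximal operator. It suffices to prove
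$$Q_n\lesssim\sum_a\mathcal M\alpha^a(n)\prod_{j\ne a}\|\beta^j\|_{\ell^2}.$$
For $|h|\le4$, choose $a=1$ and use Cauchy–Schwarz in $l$.

For the other terms, let $L\le|l|<2L$ with $L$ dyadic. Let $B^j_L$ be the $\ell^2$ norm of $\beta^j$ on $\{m:L/2\le|m-n|\le4L\}$. Where $|h+l|\ge|l|/2$, choose $a=1$. Cauchy–Schwarz in $l$ bounds these terms by
$$L^{-1/2}\sum_{|h|\le2L}\langle h\rangle^{-1/2}\alpha^1_{n+h}\,B^2_LB^3_L\lesssim\mathcal M\alpha^1(n)\,B^2_LB^3_L .$$
Where $|h+l|<|l|/2$, we have $|h|>L/2$ and $k\lesssim1/L$. Choose $a=2$ and use Cauchy–Schwarz with $h+l$ fixed. This gives $\mathcal M\alpha^2(n)B^1_LB^3_L$. Finally, sum over $L$ by Cauchy–Schwarz.

(ii) Where $|h|\le4$ or $|n_1|\ge|n|/2$, we have $\langle n\rangle\lesssim\langle n_1\rangle$. Choose $a=1$ and use $k\lesssim\langle h\rangle^{-1}$. By Young's inequality, $\gamma_h=\sum_m\beta^2_{m+h}\beta^3_m$ lies in $\ell^\rho$, where $1/\rho=2/r-1>0$. Thus $\langle h\rangle^{-1}\gamma_h\in\ell^1$, and these terms obey the required bound.

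In the remaining region, $|h|>|n|/2>|n_1|$ and $|n_2|,|n_3|\le3|l|$. Since $n_2-n_3=h$, some $a\in\{2,3\}$ has $|n_a|\ge|n|/4$. For this $a$ we have $k\lesssim\prod_{j\ne a}\langle n_j\rangle^{-1/2}$. Since $r<2$, we have $\langle\cdot\rangle^{-1/2}\beta^j\in\ell^1$, and Young's inequality finishes the proof. $\square$

Apply these lemmas with $\alpha^j_n=\|v^j_n\|_{p,T}$ and $\beta^j_n=\|v^j_n\|_{\infty,T}$. They show that $M_{\infty,2}$ controls $M_{p,r}$ for $1<r\le2$. They also show that $M_{\infty,r}$ controls $M^s_{p,q}$ whenever $s\geq0$, $1<r<2$ and $\ell^q_s\subset\ell^r$. We obtain:

**Proposition 4.** *Equation (1) is analytically locally well posed in every type I space. The lifespan in that space equals the lifespan in $M_{\infty,2}$.*

In particular, band-limited $L^p$ data give solutions in $C^\infty_tM^k_{p,1}$ for every $k$, throughout their lifespan. We call a solution *smooth* if it and all its derivatives are bounded on compact time intervals.

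## 4. Local theory for type II

Put $\bar p=\max(p,2)$, $Y=M^s_{p,q}$ and $Z=M^s_{\bar p,q}$. Admissibility gives $s+1/\bar p+1/q>1/2$.

Let $X_T(Y)$ consist of the restrictions to $[0,T]$ of functions
$$v(t)=\int e^{it\tau}V(\tau)\,d\tau,\qquad V\in L^1(\mathbb R;Y),$$
with the quotient norm. Define $B_\tau=\int e^{-it\tau}\chi(t)\mathcal T_t\,dt$.

**Lemma 5.** *If $f^j$ has spectrum in $[n_j-1,n_j+1]$ and $L\sim1+|h|+|l|$, then*
$$\|B_\tau(f^1,f^2,f^3)\|_p\lesssim L^{-2/\bar p}\Big\langle\frac{\tau-2hl}L\Big\rangle^{-2}\sum_a\|f^a\|_p\prod_{j\ne a}\|f^j\|_{\bar p}.$$

*Proof.* Let $G_j=S(t)(e^{-in_jx}f^j)$ and $(c_1,c_2,c_3)=(2h,2h+2l,2l)$. By Galilean invariance,
$$\mathcal T_t(f^1,f^2,f^3)=e^{inx+2ihlt}\,S(-t)\big[G_1(t,x-c_1t)\,\overline{G_2(t,x-c_2t)}\,G_3(t,x-c_3t)\big].$$
For $|t|\le2$ and on spectrum in $[-3,3]$, each $\partial_x^kS(t)$ is convolution with a kernel bounded by a multiple of $w(x)=\langle x\rangle^{-2}$. Each time derivative of the factor after the exponential costs $O(L)$. Integrating by parts twice, or not at all, we get
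$$|B_\tau(f^1,f^2,f^3)|\lesssim\Big\langle\frac{\tau-2hl}L\Big\rangle^{-2}\,w*P(|f^1|,|f^2|,|f^3|),$$
where
$$P(g_1,g_2,g_3)(x)=\int_{-2}^2\prod_j(w*g_j)(x-c_jt)\,dt .$$

It remains to estimate $P$. Assume $|h|\le|l|$. The case $l=0$ is trivial, so let $|l|\sim L$.

Clearly $P:(L^\infty)^3\to L^\infty$ is bounded. Next use the identity
$$\|g(x-ct)\tilde g(x-\tilde ct)\|_{L^2(\mathbb R^2)}=|c-\tilde c|^{-1/2}\|g\|_2\|\tilde g\|_2 .$$
Pair the first factor with the second, and the third with an $L^2$ test function. This shows that $P:(L^2)^3\to L^2$ has norm $O(1/L)$. Multilinear interpolation proves the lemma for $p\ge2$.

For $p<2$, note that either the largest or the smallest speed, say $c_a$, is at distance at least $|l|$ from both others. Change variables to $x-c_at$ and use Cauchy–Schwarz in $t$. This gives $\|P\|_1\lesssim L^{-1}\|g_a\|_1\prod_{j\ne a}\|g_j\|_2$. Interpolate in $g_a$ with the $L^2$ bound. $\square$

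**Lemma 6.** *Let $\Gamma=\{(h,l):L\le1+|h|+|l|<2L,\ |2hl-\tau|\le L\}$. If $q\ge2$ and $0\le s\le\frac12-\frac1q$, then, uniformly in $\tau$,*
$$\Big\|\sum_{\Gamma}\alpha^1_{n_1}\alpha^2_{n_2}\alpha^3_{n_3}\Big\|_{\ell^q_s}\lesssim L^{1-2/q-2s}\log(2L)\prod_j\|\alpha^j\|_{\ell^q_s}.$$

*Proof.* We may assume that $L$ is large and restrict to $|h|\le|l|$, so that $|l|\sim L$. In $\Gamma$, each value of $l$ occurs $O(1)$ times and each value of $h$ occurs $O(L/\langle h\rangle)$ times. By multilinear interpolation with weights, it suffices to prove the bounds $O(L)$ on $\ell^\infty$, $O(1)$ on $\ell^2$, and $O(\log L)$ on $\ell^\infty_{1/2}$.

The first follows from $|\Gamma|\lesssim L$. For the second, Cauchy–Schwarz bounds the square of the sum by
$$C\|\alpha^3\|_{\ell^2}^2\sum_\Gamma|\alpha^1_{n+h}|^2|\alpha^2_{n+h+l}|^2 .$$
Sum over $n$, using again that each $l$ occurs $O(1)$ times.

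For the third we must show that
$$\sum_\Gamma\big(\langle n_1\rangle\langle n_2\rangle\langle n_3\rangle\big)^{-1/2}\lesssim\langle n\rangle^{-1/2}\log L. \tag{6}$$
Fix $n$. On $\Gamma$,
$$(l-h)^2=(h+l)^2-2\tau+O(L). \tag{7}$$
On any part of $\Gamma$ where each value of $n_j$ occurs $O(1)$ times, $\sum\langle n_j\rangle^{-1}\lesssim\log L$.

*The part $|h|\le|l|/4$.* Here $|l-h|\sim L$. By (7), $n_2$ has bounded multiplicity, as does $n_3$. The terms with $|n_1|\ge|n|/2$ therefore satisfy (6), by Cauchy–Schwarz.

For the other terms, $|h|\sim|n|\le|l|/2$ and $|n_2|,|n_3|\gtrsim L$. They contribute at most a constant times
$$\frac1L\cdot\frac L{\langle n\rangle}\sum_{|n_1|\le|n|}\langle n_1\rangle^{-1/2}\lesssim\langle n\rangle^{-1/2}.$$

*The part $|h|>|l|/4$.* Here $n_1$ and $n_3$ have bounded multiplicity, so the terms with $|n_2|\ge|n|/20$ satisfy (6).

For the other terms, $|n_2|\le2|l|/19$. Hence $|n|\lesssim L$ and $|n_1|,|n_3|\gtrsim L$. Let $1\le A\lesssim L$. If $|n_2|\le A$, then $h+l$ lies in an interval of length $2A$. By (7), $|l-h|$ then lies in an interval of length $O((AL)^{1/2})$. So there are $O((AL)^{1/2})$ possible values of $l$, and hence $O((AL)^{1/2})$ such terms. Summing over dyadic $A\sim\langle n_2\rangle$ gives $L^{-1/2}\log L\lesssim\langle n\rangle^{-1/2}\log L$. $\square$

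**Proposition 7.** *For type II triples, $Z$ controls $Y$ and itself. Thus (1) is analytically locally well posed in $Y$, with the same lifespan as in $Z$.*

*Proof.* Decompose according to dyadic $L$ and the conditions $|2hl-\tau-kL|\le L$, $k\in\mathbb Z$. Such a piece is empty unless $\langle\tau\rangle\lesssim\langle k\rangle L^2$. By Lemmas 5 and 6, it contributes to $B_\tau$ with constant
$$\langle k\rangle^{-2}L^{1-2/\bar p-2/q-2s}\log(2L).$$
The exponent of $L$ is negative. Hence, for some small $\theta>0$,
$$\|B_\tau(f^1,f^2,f^3)\|_Y\lesssim\langle\tau\rangle^{-2\theta}\sum_a\|f^a\|_Y\prod_{j\ne a}\|f^j\|_Z .$$

Let $e_\tau(t)=\int_0^te^{it'\tau}dt'$. On $[0,T]$,
$$e_\tau(t)=\frac{e^{it\tau}-1}{i\tau}=t\chi(t/T)\int_0^1e^{irt\tau}dr .$$
Its norm in the scalar version of $X_T$ is therefore $\lesssim\min(|\tau|^{-1},T)\le T^\theta|\tau|^{\theta-1}$. Moreover,
$$\mathcal I(v^1,v^2,v^3)=\frac1{2\pi}\int_{\mathbb R^4} e_{\tau+\tau_1-\tau_2+\tau_3}\,B_\tau\big(V^1(\tau_1),V^2(\tau_2),V^3(\tau_3)\big)\,d\tau\,d\tau_1d\tau_2d\tau_3 .$$
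Since $\sup_{\tau_0}\int\langle\tau\rangle^{-2\theta}|\tau-\tau_0|^{\theta-1}d\tau<\infty$, we obtain (5). The case $p=\bar p$ shows that $Z$ controls itself. $\square$

## 5. Optimality and unconditional uniqueness

### Proof of (B)

We may assume $T\le1$. The cubic term in the expansion of $v$ with datum $\varepsilon f$ is $-2i\sigma\varepsilon^3\mathcal I(f,f,f)$. A $C^3$ solution map would therefore give
$$\sup_{t\le T}\|\mathcal I(f,f,f)(t)\|_Y\lesssim\|f\|_Y^3\qquad\text{for all Schwartz } f. \tag{8}$$
If $\hat f,\hat g\ge0$, then
$$\Lambda:=\operatorname{Re}\int_0^T\langle\mathcal I(f,f,f)(t),g\rangle\,dt=c\int_{\mathbb R^3}\frac{1-\cos T\Phi}{\Phi^2}\hat f(\xi_1)\hat f(\xi_2)\hat f(\xi_3)\hat g(\xi_1-\xi_2+\xi_3)\,d\xi,$$
with $c>0$ and a nonnegative integrand. Fix $\phi$ with $0\le\hat\phi\in C_c^\infty((-\frac1{10},\frac1{10}))$ and $\hat\phi(0)=1$.

If $s<0$, take $f=g=e^{iNx}\phi$. Then $\Lambda>0$ is independent of $N$, whereas (8) gives $\Lambda\lesssim N^{2s}\to0$.

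If $s\ge0$ and the triple is not admissible, then $s+\frac1p+\frac1q\le\frac12$ and $q>2$. Take $g=\phi$ and
$$f=\phi+(\log N)^{-1/q}\sum_{m=2}^Nm^{-1/2}e^{imx}\phi(x/m).$$
Then
$$\|f\|_Y^q\lesssim1+(\log N)^{-1}\sum_{m=2}^N m^{q(s+1/p-1/2)}\lesssim1 .$$
Keep only the region where $\xi_1\in\operatorname{supp}\hat\phi$ and $\xi_2,\xi_3$ both lie in the spectrum of the $m$-th summand. There $|\Phi|\le1$, and for large $m$ this region contributes $\gtrsim T^2(\log N)^{-2/q}m^{-1}$. So $\Lambda\gtrsim T^2(\log N)^{1-2/q}\to\infty$, contradicting (8). $\square$

### Proof of (C)

Let $E$ be the Lorentz space $\ell^{3/2,3}$, with a translation invariant Banach lattice norm. Then $\ell^{3/2}\subset E\subset\ell^2$. The hypotheses and Hölder's inequality in Lorentz spaces give $\ell^q_s\subset E$. Put $\|f\|_*=\|(\|f_n\|_\infty)_n\|_E$, so that $\|f\|_*\lesssim\|f\|_Y$.

For any translate $\phi_y$ of the function $\phi$ above,
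$$|\widehat{\phi_yf}(\xi)|\lesssim\sum_{|n-\xi|\le2}\|f_n\|_\infty .$$
The inverse Fourier transform maps $L^{3/2,3}$ to $L^3$, by real interpolation. Therefore
$$\|f\|_{L^3_{\rm ul}}\lesssim\|f\|_*. \tag{9}$$

Thus the frequency truncations of any $u\in C([0,T];Y)$ converge in $C([0,T];L^3_{\rm ul})$. In particular, the solutions of Section 3 are distributional solutions. Conversely, any distributional solution satisfies
$$\partial_tv_n=-2i\sigma S(-t)\Box_n(|u|^2u)\in C_tL^\infty,$$
and its cubic term may be expanded into frequency triples as the limit of these truncations. All bounds below are uniform in the truncation.

Let $u,\tilde u$ be two such solutions with the same datum. Let $T\le1$ and $d=\sup_{t\le T}\|v-\tilde v\|_*$. Constants may now depend on the norms of the two solutions. Since $\Box_n:L^1_{\rm ul}\to L^\infty$ is uniformly bounded, (9) gives
$$\|\partial_tv_n\|_\infty+\|\partial_t\tilde v_n\|_\infty\lesssim1,\qquad\|\partial_t(v_n-\tilde v_n)\|_\infty\lesssim d, \tag{10}$$
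uniformly in $n$.

Write the difference of the cubic terms as three trilinear terms, each with one factor $v-\tilde v$. Let $\alpha^j_n$ be the $L^\infty$ norm of the $n$-th block of the $j$-th factor at a given time. Fix $A\ge5$. We use
$$\Big\|\sum_l\alpha^1_{n+h}\alpha^2_{n+h+l}\alpha^3_{n+l}\Big\|_{E}\le\|\alpha^1\|_E\|\alpha^2\|_{\ell^2}\|\alpha^3\|_{\ell^2}\lesssim d\qquad\text{for each }h. \tag{11}$$
By (3) and (11), the triples with $\min(|h|,|l|)\le A$ contribute $O(TAd)$ to $\|v-\tilde v\|_*$.

For the other triples, integrate by parts once using (4). For $|h|\le|l|$ we have $|hl|^{-1}\le h^{-2}$. By (11), the boundary terms therefore contribute $O(d/A)$.

In the remaining integrals, bound the differentiated factor by (10). Let $\varkappa_n=\langle n\rangle^{-1}$. The resulting sums are bounded by
$$\varkappa*\big(\alpha^3\,(\varkappa*\alpha^2)\big),\qquad(\varkappa*\alpha^1)(\varkappa*\alpha^3),\qquad\varkappa*\big(\alpha^1\,(\varkappa*\alpha^2)\big).$$
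Convolution with $\varkappa$ maps $\ell^2\to\ell^3$ and $\ell^{6/5}\to\ell^{3/2}$. So each of these expressions is bounded from $\ell^2\times\ell^2$ to $\ell^{3/2}\subset E$. The integrals therefore contribute $O(Td)$.

Altogether $d\le C(TA+A^{-1})d$. Choosing $A$ large and then $T$ small gives $d=0$. Iterating in time proves (C). $\square$

## 6. An almost conserved norm

In this section $2\le p\le\infty$, $2\le q<\infty$ and $0\le s\le\frac12-\frac1q$. Put
$$\nu=s+\tfrac1q,\qquad\epsilon=\tfrac\nu4,\qquad\beta=\tfrac12+\epsilon .$$
We use the standard product estimate $\|gh\|_{H^\gamma}\lesssim\|g\|_{H^\beta}\|h\|_{H^\gamma}$ for $|\gamma|\le\beta$. By localization, it remains true with "ul" on either norm on the right, or on all three norms.

### 6.1. Long windows

For $R\ge1$ and a Schwartz function $\vartheta$, write $\vartheta_y(x)=\vartheta(x/R-y)$. For any two nonzero Schwartz windows and $|\gamma|\le1$,
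$$\|\tilde\vartheta_yg\|_{H^\gamma}\lesssim\int\langle y-y'\rangle^{-2}\|\vartheta_{y'}g\|_{H^\gamma}\,dy', \tag{12}$$
uniformly in $R$. To see this, insert $1=c\int|\vartheta_{y'}|^2dy'$. Thus the $L^p_y$ norm of $\|\vartheta_yg\|_{H^\gamma}$ is independent of the window up to constants, and it dominates the $L^{\tilde p}_y$ norm for $\tilde p\ge p$.

Fix a window $\vartheta$ with spectrum in $[-1,1]$, and define
$$|f|_R=\big\|\,\|\vartheta_yf\|_2\,\big\|_{L^p_y},\qquad N_R(f)=\big\|(|f_n|_R)_n\big\|_{\ell^q_s}.$$
The norm $|\cdot|_R$ is translation invariant, so convolution with an $L^1$ kernel is bounded on it. Bernstein's and Hölder's inequalities give
$$\|f_n\|_p\lesssim|f_n|_R\lesssim R^{1/2-1/p}\|f_n\|_p . \tag{13}$$
Almost orthogonality and Minkowski's inequality give
$$\big\|\,\|\vartheta_ye^{-i\xi x}f\|_{H^\gamma}\big\|_{L^p_y}^2\lesssim\sum_n\langle n-\xi\rangle^{2\gamma}|f_n|_R^2 . \tag{14}$$

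*Scaling.* Equation (1) is invariant under $u^\lambda(t,x)=\lambda^{-1}u(t/\lambda^2,x/\lambda)$. For $R\ge\lambda\ge1$ we have
$$\lambda^{-2}\|f\|_{M^s_{p,q}}\lesssim N_R(f^\lambda)\lesssim\lambda^{-\nu}(R/\lambda)^{\frac12-\frac1p}(\log2\lambda)^{\frac12-\frac1q}\|f\|_{M^s_{p,q}} . \tag{15}$$
For the upper bound, use $|g^\lambda|_R=\lambda^{-1/2}|g|_{R/\lambda}$ together with (13) and (14):
$$|\Box_nf^\lambda|_R\lesssim\lambda^{-1/2}(R/\lambda)^{\frac12-\frac1p}\Big(\sum_{|m-\lambda n|\le2\lambda}\|f_m\|_p^2\Big)^{1/2}.$$
Now apply Hölder's inequality with $\frac1k=\frac12-\frac1q\ge s$. On this range of $m$, the $\ell^k$ norm of $\langle m\rangle^{-s}$ is $\lesssim\langle n\rangle^{-s}\lambda^{1/k-s}(\log2\lambda)^{1/k}$. The lower bound follows from (13) and
$$\|f_m\|_p\lesssim\lambda^{1-1/p}\sum_{|n-m/\lambda|\le2}\|\Box_nf^\lambda\|_p .$$

*Negative Sobolev norms.* Let $\omega=\operatorname{sech}(x/R-y)$. For functions $F(\xi,y)$ put $\|F\|_{\mathcal Y}=\big\|\langle\xi\rangle^s\|F\|_{L^p_y}\big\|_{L^q_\xi}$. Define
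$$b_0(\xi,y)=\|\omega^2e^{-i\xi x}f\|_{H^{-1}},\qquad b(\xi,y)=\|\omega e^{-i\xi x}f\|_{H^{\beta-1}},\qquad\delta(f)=\sup_\xi\|e^{-i\xi x}f\|_{H^{\beta-1}_{\rm ul}} .$$
Then
$$\|b_0\|_{\mathcal Y}\lesssim N_R(f),\qquad\|b^2\|_{\mathcal Y}+\delta(f)^2\lesssim N_R(f)^2 . \tag{16}$$

The first bound follows from (14) and Young's inequality in $\ell^{q/2}$, since $\langle\cdot\rangle^{2s-2}\in\ell^1$.

For the second, put $\alpha_n=|f_n|_R$. By (12) and (14),
$$\langle\xi\rangle^s\|b^2\|_{L^p_y\cap L^\infty_y}\lesssim\sum_n\Big(\langle n-\xi\rangle^{2\epsilon-1}\langle n\rangle^s\alpha_n^2+\langle n-\xi\rangle^{s+2\epsilon-1}\alpha_n^2\Big).$$
Since $3\epsilon<\nu$, we have $\langle n\rangle^s\alpha_n^2\in\ell^{1/(1/q+3\epsilon)}$ and $\alpha_n^2\in\ell^{1/(\nu+3\epsilon)}$, both with norm $\lesssim N_R(f)^2$. The two kernels lie in $\ell^{1/(1-3\epsilon)}$ and $\ell^{1/(1-s-3\epsilon)}$, respectively. Young's inequality bounds the right side in $L^q_\xi\cap L^\infty_\xi$. Since $\delta(f)\lesssim\sup b$, this proves (16).

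### 6.2. The Lax pair

Let $u$ be a smooth solution and $\zeta=\kappa-i\xi$, with $\kappa\ne0$. Equation (1) is the compatibility condition of
$$\psi_x=\begin{pmatrix}-\zeta/2&u\\ \sigma\bar u&\zeta/2\end{pmatrix}\psi,\qquad
\psi_t=i\begin{pmatrix}\zeta^2/2-\sigma|u|^2&u_x-\zeta u\\-\sigma(\bar u_x+\zeta\bar u)&-\zeta^2/2+\sigma|u|^2\end{pmatrix}\psi . \tag{17}$$
So each value of $\psi(0,0)$ determines a joint solution.

Put $[\psi,\tilde\psi]=\psi_2\overline{\tilde\psi_2}-\sigma\psi_1\overline{\tilde\psi_1}$. Where $[\psi,\psi]>0$, define
$$\rho=\frac{|\psi_1|^2}{[\psi,\psi]},\qquad z=\frac{\psi_1\overline{\psi_2}}{[\psi,\psi]},\qquad j=2\operatorname{Im}(u\bar z).$$
Direct differentiation gives
$$\partial_x\log[\psi,\psi]=\kappa(1+2\sigma\rho),\qquad(\partial_t+2\xi\partial_x)\log[\psi,\psi]=-2\sigma\kappa j, \tag{18}$$
$$\rho_x=2\operatorname{Re}(u\bar z)-2\kappa|z|^2,\qquad|z|^2=\rho(1+\sigma\rho). \tag{19}$$
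Cross-differentiating (18) gives the conservation law
$$(\partial_t+2\xi\partial_x)\rho+j_x=0. \tag{20}$$
The same differentiation shows that $[\psi,\tilde\psi]$ is constant in $(t,x)$ if $\tilde\psi$ solves (17) with parameter $-\bar\zeta$.

The ratio $m=\psi_1/\psi_2$ obeys the Riccati equations
$$m_x+\zeta m=u-\sigma\bar um^2, \tag{21}$$
$$m_t=i\big[u_x-\zeta u+(\zeta^2-2\sigma|u|^2)m+\sigma(\bar u_x+\zeta\bar u)m^2\big]. \tag{22}$$

Suppose that $\delta=\delta(u(t))$ is sufficiently small on a time interval, and let $\frac12\le|\kappa|\le2$. The contraction principle for $m=(\partial_x+\zeta)^{-1}(u-\sigma\bar um^2)$ gives a *small solution* $m_\zeta$ of (21), with
$$\|e^{-i\xi x}m_\zeta\|_{H^\beta_{\rm ul}}\lesssim\delta,\qquad\|m_\zeta-(\partial_x+\zeta)^{-1}u\|_\infty\lesssim\delta^3 . \tag{23}$$
It is holomorphic in $\zeta$, and smooth in $(t,x)$ with bounded derivatives.

This solution also satisfies (22). Indeed, by (1) and (21), the difference $W$ of the two sides of (22) solves $W_x+\zeta W=-2\sigma\bar umW$. Since $W$ and its derivatives are bounded, the contraction estimate forces $W=0$.

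Consequently $m_\zeta=\psi_1/\psi_2$ for the solution of (17) with $\psi(0,0)=(m_\zeta(0,0),1)$. Thus (20) holds with
$$\rho=|m|^2/D,\qquad z=m/D,\qquad D=1-\sigma|m|^2 .$$

### 6.3. Almost conservation

**Proposition 8.** *There are $\delta_1>0$ and $C_0,R_0\ge1$, depending only on $p,q,s$, with the following property. Let $R\ge R_0$ and $t_*\le R$. Let $u\in C([0,t_*];M^s_{p,q})$ be a smooth solution such that*
$$\delta(u(t))\big(1+N_R(u(t))\big)\le\delta_1\qquad(0\le t\le t_*).$$
*Then $N_R(u(t))\le C_0N_R(u(0))$ on $[0,t_*]$.*

*Proof.* Let $\zeta=1-i\xi$, $m=m_\zeta$ and $w=\partial_\zeta m$. Write $N=N_R(u(t))$, and form $b_0,b,\delta$ from $u(t)$. In the Sobolev norms below, the factor $e^{-i\xi x}$ is understood.

*Weighted bounds.* Since $\|\omega_x/\omega\|_{C^1}\lesssim1/R$, commuting $\omega^k$ through $\partial_x+\zeta'$ gives, for large $R$,
$$\|\omega^k(\partial_x+\zeta')^{-1}g\|_{H^{\gamma+1}}\lesssim\|\omega^kg\|_{H^\gamma}.$$
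Here $k\in\{1,2\}$, $-1\le\gamma\le0$ and $|\zeta'-\zeta|\le\frac12$.

Let $r_{\zeta'}=m_{\zeta'}-(\partial_x+\zeta')^{-1}u$. By (21), (23) and the product estimate,
$$\|\omega m_{\zeta'}\|_{H^\beta}\lesssim b,\qquad\|\omega^2r_{\zeta'}\|_{H^\beta}\lesssim\|\omega\bar u\cdot\omega m_{\zeta'}\cdot m_{\zeta'}\|_{H^{\beta-1}}\lesssim\delta b^2 .$$
Cauchy's formula then gives
$$\big\|\omega^2\big(w+(\partial_x+\zeta)^{-2}u\big)\big\|_{H^\beta}\lesssim\delta b^2 . \tag{24}$$
Put $b_1=b_0+\delta b^2$. By these bounds and (16),
$$\|\omega^2m\|_2+\|\omega^2w\|_{H^\beta}\lesssim b_1,\qquad\|b_1\|_{\mathcal Y}\lesssim N+\delta N^2\lesssim N . \tag{25}$$

*The energy.* Apply $\partial_\zeta\partial_{\bar\zeta}=\frac14(\partial_\kappa^2+\partial_\xi^2)$ to (20). This gives $(\partial_t+2\xi\partial_x)e+J_x=0$, where
$$e=\frac{1+\sigma|m|^2}{D^3}|w|^2\sim|w|^2,\qquad J=\partial_\xi\rho+\frac{4\sigma|w|^2}{D^3}\operatorname{Im}(u\bar m).$$
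Let $\mathcal E(t,\xi,y)=\int\omega^4e\,dx$.

For $|\xi-n|\le\frac12$, the operator $\Box_n(\partial_x+\zeta)^2$ has a kernel bounded in $L^1$. Hence $|u_n|_R\lesssim|(\partial_x+\zeta)^{-2}u|_R$. By (12), (16) and (24),
$$N\lesssim\|\mathcal E^{1/2}\|_{\mathcal Y}+\delta N^2 .$$
For small $\delta_1$, this and (25) show that $\|\mathcal E^{1/2}\|_{\mathcal Y}\sim N$.

*The flux.* We have
$$\Big(\partial_t+\frac{2\xi}R\partial_y\Big)\mathcal E=-\frac4R\int\tanh(x/R-y)\,\omega^4J\,dx .$$
Since $|\partial_\xi\rho|\lesssim|m||w|$, the first term of $J$ contributes $O(b_1^2/R)$.

For the second term, use the duality of $H^{\beta-1}$ and $H^{1-\beta}$, the inequality $1-\beta\le\beta$, and the product estimate. Its contribution is at most a constant times
$$R^{-1}\|u\|_{H^{\beta-1}_{\rm ul}}\|mD^{-3}\|_{H^\beta_{\rm ul}}\|\omega^2w\|_{H^\beta}^2\lesssim b_1^2/R .$$

Integrate along the lines $y+2\xi t/R$. These shifts preserve the $\mathcal Y$ norm. Since $p,q\ge2$, Minkowski's inequality with exponents $p/2$ and $q/2$ gives
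$$N_R(u(t))^2\lesssim N_R(u(0))^2+\frac1R\int_0^tN_R(u(t'))^2\,dt' .$$
Gronwall's inequality completes the proof. $\square$

## 7. The a priori bound in $M_{\infty,2}$

Now let $(p,q,s)=(\infty,2,0)$, so that $\beta=5/8$. To reach time $T$ after rescaling we take $R=\lambda^2T$. Then (15) shows that $N_R(f^\lambda)$ is bounded, but not that it is small. To apply Proposition 8 we must show separately that $\delta(u^\lambda)$ stays small.

Fix $T\ge1$ and a nonnegative sequence $\gamma$ with $\|\gamma\|_{\ell^2}\le\varepsilon_0$, where $\varepsilon_0$ is a small absolute constant. Let $u$ be a smooth solution on $[0,T']\subset[0,T]$ whose datum satisfies $\|f_n\|_\infty\le\gamma_n$. Put
$$a(\xi)=\sum_n\langle n-\xi\rangle^{-2}\gamma_n^2 .$$
Then $a\in L^1(\mathbb R)$ and $a\lesssim1$. By (14) with $R=1$, we have $\|g\|_{L^2_{\rm ul}}\lesssim\|g\|_{M_{\infty,2}}$ for every $g$.

### 7.1. A subharmonic function

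For $|\kappa|\ge\frac12$, the operator $(\partial_x+\zeta)^{-1}:L^1_{\rm ul}\to L^\infty$ is uniformly bounded. Since $\|f\|_{L^2_{\rm ul}}\lesssim\varepsilon_0$, equation (21) at $t=0$ has exactly one solution $m^0_\zeta$ with $\|m^0_\zeta\|_\infty\le1$. It is holomorphic in $\zeta$, and $\|m^0_\zeta\|_\infty\lesssim\varepsilon_0$.

Moreover, $\|\bar f(m^0_\zeta)^2\|_{L^1_{\rm ul}}\lesssim\varepsilon_0^2\|m^0_\zeta\|_{L^2_{\rm ul}}$. Absorbing this term gives
$$\|m^0_{\pm1-i\xi}\|_{L^2_{\rm ul}}^2\lesssim\|(\partial_x\pm1-i\xi)^{-1}f\|_{M_{\infty,2}}^2\lesssim a(\xi). \tag{26}$$

Let $\psi_\zeta$ solve (17) with $\psi_\zeta(0,0)=(m^0_\zeta(0),1)$. It is holomorphic in $\zeta$. For $|\kappa|\ge1$ it has the following two properties.

**(P1)** *We have $[\psi_\zeta,\psi_\zeta]>0$ and $0\le\rho\le\max(1,\|u\|_\infty)$ everywhere.*

This is clear if $\sigma=-1$. Let $\sigma=1$ and $\kappa\ge1$; the case $\kappa\le-1$ is symmetric. At $t=0$ we have $\partial_x\psi_2=(\zeta/2+\bar fm^0)\psi_2$, so $\psi\to0$ as $x\to-\infty$. This persists for $t>0$, because the second matrix in (17) is bounded. Since $\partial_x[\psi,\psi]=\kappa|\psi|^2>0$, positivity follows.

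By (19), $\rho_x\le\|u\|_\infty^2-\rho^2$. A value $\rho>\|u\|_\infty$ would force $\rho$ to blow up at a finite point to the left, which is impossible.

**(P2)** *Let $\lambda\geq1$, and suppose that $\delta(u^\lambda)$ is small on $[0,\lambda^2t_*]$. Then, for $|\kappa|=\lambda$ and $t\le t_*$, the ratio $\psi_{\zeta,1}/\psi_{\zeta,2}$ at $(t,x)$ equals the small solution for $u^\lambda$ with parameter $\zeta/\lambda$, evaluated at $(\lambda^2t,\lambda x)$.*

Indeed, the latter function solves (21) and (22), and it agrees with $m^0_\zeta$ at $t=0$ by uniqueness.

For $\operatorname{Re}\zeta\ge1$, put $\psi_+=\psi_\zeta$ and $\psi_-=\psi_{-\bar\zeta}$, and use the same subscripts for $m,\rho,z,j$. The quantity $[\psi_+,\psi_-]$ is independent of $(t,x)$, holomorphic in $\zeta$, and nonzero. Define
$$H(t,x,\zeta)=-\sigma\log\frac{[\psi_+,\psi_+]\,[\psi_-,\psi_-]}{|[\psi_+,\psi_-]|^2}.$$
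Wherever the ratios $m_\pm$ are finite,
$$H=-\sigma\log\Big(1-\sigma\frac{|m_+-m_-|^2}{|1-\sigma m_+\overline{m_-}|^2}\Big).$$
So $H\ge0$, and $H\sim|m_+-m_-|^2$ where both ratios are small. By (18),
$$H_x=2\kappa(\rho_--\rho_+),\qquad(\partial_t+2\xi\partial_x)H=2\kappa(j_+-j_-). \tag{27}$$

*$H$ is subharmonic in $\zeta$.* The vectors $\psi_+$ and $\overline{\psi_-}$ are holomorphic. For $\sigma=-1$, use that $\log(|\psi_1|^2+|\psi_2|^2)$ is subharmonic. For $\sigma=1$, write
$$-\log[\psi,\psi]=-\log|\psi_2|^2-\log(1-|m|^2).$$
By (P1), $\psi_2\ne0$ and $|m|<1$. The first term is therefore harmonic and the second is subharmonic.

*$H$ is bounded on $\operatorname{Re}\zeta\ge1$, by a constant depending on $u$.* For bounded $\kappa$ this follows from (P1) and the second identity in (27). For large $\kappa$ it follows from (P2) with $\lambda=\kappa$, because $\delta(u^\kappa)\lesssim\|u\|_\infty/\kappa$.

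Hence $H$ is dominated by the Poisson integral of its values on the line $\operatorname{Re}\zeta=1$.

### 7.2. Non-concentration

**Lemma 9.** *Let $\lambda\ge2$ and $t_*\le T'$. Suppose that $\int_{x_0}^{x_0+\lambda}|u(t)|^2dx\le A\lambda$ for all $x_0$ and all $t\le t_*$. Then, for $t\le t_*$, $x\in\mathbb R$ and $\operatorname{Re}\zeta=\lambda$,*
$$H(t,x,\zeta)\le C(A,T)\,\Omega(\lambda),\qquad\Omega(\lambda):=\frac1\lambda+\int\min\big(a(\xi),\lambda^{-1/2}\big)\,d\xi .$$

By dominated convergence, $\Omega(\lambda)\to0$ as $\lambda\to\infty$.

*Proof.* Constants may depend on $A$ and $T$. We first estimate $H$ at $\zeta=1-i\xi$. For $1\le\ell\le\lambda$, let $\phi=\operatorname{sech}((x-y-2\xi t)/\ell)$, and set
$$I(t)=\sup_y\sum_\pm\int\phi\rho_\pm\,dx,\qquad F(t)=\sup_y\sum_\pm\int\phi|u||z_\pm|\,dx,\qquad G(t)=\sup_y\sum_\pm\int\phi|z_\pm|^2dx .$$
These are finite by (P1). The hypothesis and Cauchy–Schwarz give $F^2\lesssim\lambda G$. We claim that
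$$F\lesssim1+\lambda\min(1,I). \tag{28}$$

If $\sigma=-1$, then $|z|^2\le\rho\le1$, so $G\le I\lesssim\lambda$. Thus $F\lesssim\min(\lambda,(\lambda I)^{1/2})$, which implies (28).

If $\sigma=1$, then $I\le G$. Integrating (19) against $\phi$ gives $2G\le2F+I/\ell$. Hence $G\le2F$, and so $F\lesssim\lambda$. Next, (19) and the fundamental theorem of calculus on unit intervals give
$$\|\rho_\pm\|_\infty\lesssim I+F+G\lesssim F .$$
Therefore $G\lesssim I(1+F)$, and $F^2\lesssim\lambda I(1+F)$. So either $F\le1$ or $F\lesssim\lambda I$. This proves (28).

By (20) and (26),
$$I(t)\lesssim\ell a(\xi)+\ell^{-1}\int_0^tF\,dt' .$$
Let $\bar H=\int\phi H\,dx\big/\int\phi\,dx$. By (26) and (27),
$$\bar H(t)\lesssim a(\xi)+\ell^{-1}\int_0^tF\,dt' .$$
Since $\phi$ has exponential tails, the first identity in (27) also gives
$$|H(t,y+2\xi t,\zeta)-\bar H(t)|\lesssim\int\phi|H_x|\,dx\lesssim I(t).$$
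Combining these bounds with (28), we obtain
$$I(t)+\sup_xH(t,x,1-i\xi)\lesssim\ell a(\xi)+\frac1\ell\int_0^t\big(1+\lambda\min(1,I)\big)\,dt' .$$

With $\ell=\lambda$, Gronwall's inequality gives $H\lesssim\lambda a(\xi)+\lambda^{-1}$. With $\ell=\lambda^{1/2}$, we get $H\lesssim\lambda^{1/2}$ directly. Hence
$$H(t,x,1-i\xi)\lesssim\lambda^{-1}+\lambda\min\big(a(\xi),\lambda^{-1/2}\big).$$
The Poisson kernel for a point with $\operatorname{Re}\zeta=\lambda$ has integral $1$ and is $O(1/\lambda)$. The lemma follows. $\square$

### 7.3. The bootstrap

**Proposition 10.** *We have $\sup_{0\le t\le T'}\|u(t)\|_{M_{\infty,2}}\le C(T,\gamma)$.*

*Proof.* Let $\lambda$ be large and $R=\lambda^2T$. Write $d(g)=\sup_n\|g_n\|_\infty$.

By (15), $N_R(f^\lambda)\le N_0:=CT^{1/2}$. Using (15) with window length $\lambda$ instead, together with (13), gives $d(f^\lambda)\lesssim\lambda^{-1/2}$.

Apply (14) with unit windows. Since $\langle\cdot\rangle^{-3/4}\in\ell^{3/2}$, Hölder's inequality and (13) give
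$$\delta(g)^3\lesssim\big\|(\|g_n\|_\infty)_n\big\|_{\ell^6}^3\lesssim d(g)^2N_R(g). \tag{29}$$

Suppose that on $[0,\lambda^2t_*]$ we have
$$N_R(u^\lambda)\le2C_0N_0,\qquad d(u^\lambda)\le\eta . \tag{30}$$
If $\eta$ is small in terms of $T$, then (29) allows us to apply Proposition 8. Hence $N_R(u^\lambda)\le C_0N_0$.

By (14), $|u^\lambda|_R\lesssim N_0$. Undoing the scaling, $u$ has mass $O(\lambda N_0^2)$ on every interval of length $\lambda T$. So Lemma 9 applies with $A$ depending only on $T$. By (P2), the small solutions associated with $u^\lambda$ therefore satisfy
$$\|m_{1-in}-m_{-1-in}\|_\infty\le C_T\,\Omega(\lambda)^{1/2}\qquad\text{for all }n\in\mathbb Z .$$

On the other hand, (23) gives
$$m_{1-in}-m_{-1-in}=2\big(1-(\partial_x-in)^2\big)^{-1}u^\lambda+O_{L^\infty}\big(\delta(u^\lambda)^3\big).$$
Apply $\Box_n(1-(\partial_x-in)^2)$, which is bounded on $L^\infty$ uniformly in $n$. By (29),
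$$d(u^\lambda)\le C_T\,\Omega(\lambda)^{1/2}+CN_0\eta^2 .$$

Choose first $\eta=\eta(T)$ small and then $\lambda=\lambda(T,\gamma)$ large. The right side is then at most $\eta/2$, and (30) holds strictly at $t=0$. Both bounds in (30) have been improved, so by continuity they hold on all of $[0,\lambda^2T']$. Finally, (15) gives $\|u(t)\|_{M_{\infty,2}}\lesssim\lambda^2N_0$. $\square$

## 8. Proof of Theorem 1(A)

Let $u^N$ be the smooth solution with datum $f^N=\sum_{|n|\le N}f_n$. Since $q<\infty$, we have $f^N\to f$ in $Y$.

Suppose that the $u^N$ exist on $[0,T]$ and are bounded there in $Y$, uniformly in $N$. Apply the local theory on finitely many intervals of equal length. It shows that the solution $u$ with datum $f$ exists on $[0,T]$ and that $u^N\to u$ in $C([0,T];Y)$. Analyticity of the solution map near $f$ then follows by composing the local solution maps. It remains to prove global existence.

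**The space $M_{\infty,2}$.** For $\lambda_0\ge1$, Cauchy–Schwarz gives, uniformly in $N$,
$$\|\Box_n(f^N)^{\lambda_0}\|_\infty\le\gamma_n:=C\lambda_0^{-1/2}\Big(\sum_{|m-\lambda_0n|\le2\lambda_0}\|f_m\|_\infty^2\Big)^{1/2}.$$
Fix $\lambda_0$ so large that $\|\gamma\|_{\ell^2}\le\varepsilon_0$, and apply Proposition 10 to $(u^N)^{\lambda_0}$. Together with (15), it bounds $u^N$ in $M_{\infty,2}$ on bounded time intervals, uniformly in $N$. By Proposition 4, the $u^N$ are global. Hence so is $u$.

**Type I spaces.** Global existence follows from the previous case and Proposition 4. In particular, band-limited $L^p$ data give global smooth solutions with values in every $M^k_{p,1}$.

**Type II spaces.** By Proposition 7 we may assume $p\ge2$. The global smooth solutions $u^N$ belong locally in time to the solution class of Section 4, so they are the solutions constructed there.

Let $T\ge1$ and $R=\lambda^2T$. By (15) and admissibility,
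$$\sup_NN_R\big((f^N)^\lambda\big)\lesssim T^{1/2}\lambda^{\frac12-\frac1p-\frac1q-s}(\log2\lambda)^{1/2}\|f\|_Y\longrightarrow0\qquad(\lambda\to\infty).$$
By (16), $\delta\lesssim N_R$. For large $\lambda$, Proposition 8 and a continuity argument therefore give $N_R((u^N)^\lambda)\le1$ on $[0,R]$. By (15), $\|u^N(t)\|_Y\lesssim\lambda^2$ on $[0,T]$, uniformly in $N$. This completes the proof. $\blacksquare$
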